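# Profinite rigidity of fibring without subgroup separability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that twisted Alexander polynomials detect algebraic fibring in every residually finite group of positive deficiency and in every residually finite Poincaré duality group of dimension three. We also prove a profinite transfer theorem valid for all finitely generated groups. Together they show that the profinite completion determines the set of fibred classes, up to linear isomorphism, in a class containing these groups, finitely presented LERF groups, and their finite products. This strengthens the main results of Hughes and Kielak.

## 1. Introduction

Homology has integer coefficients unless indicated. Let $G$ be finitely generated. Call a nonzero class $\varphi\in H^1(G;\mathbb Q)$

- **fibred** if $\ker\varphi$ is finitely generated;
- **monic** if $H_1(U\cap\ker\varphi)$ is a finitely generated abelian group for every finite-index $U\le G$.

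Fibred classes are monic. To explain the name, let $\varphi$ be onto $\mathbb Z$ and let $\alpha\colon G\to Q$ be a finite quotient. By Shapiro's lemma, $H_1(G;\mathbb ZQ[t^{\pm1}])$ is a finite direct sum of copies of $H_1(\ker\alpha\cap\ker\varphi)$. A finitely generated $\mathbb Z[t^{\pm1}]$-module is finitely generated over $\mathbb Z$ exactly when its order has highest and lowest coefficients $\pm1$. So $\varphi$ is monic exactly when all its first twisted Alexander polynomials have this form.

### Previous results

Friedl and Vidussi [FV] proved that twisted Alexander polynomials detect fibred 3-manifolds. Jaikin-Zapirain [J1] showed that fibring is a profinite invariant of compact 3-manifolds. Hughes and Kielak [HK, Theorems A, B, D] proved the following.

- **(HK1)** In a finitely presented LERF group, a class is fibred if and only if all its first twisted Alexander polynomials are nonzero.
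- **(HK2)** Among finite products of finitely presented LERF groups, the existence of a fibred class is a profinite invariant.
- **(HK3)** A LERF $\mathrm{PD}_3$-group with the profinite completion of a closed hyperbolic 3-manifold group is itself such a group.

Hughes, Llosa Isenrich, Py, Stover and Vidussi [HLPSV] proved that the BNS invariant of a Kähler group is a profinite invariant, and asked about matching BNS invariants by a linear isomorphism in general. Suciu [Su] transfers tropical bounds for these invariants when the jump loci are unions of torsion-translated tori. Hughes and Kudlinska [HKu] obtain profinite invariants of free-by-cyclic groups with first Betti number one. Sikorav [Si] detects invertibility of square matrices over Novikov rings in finite covers, for virtually residually torsion-free nilpotent groups.

### New results

**Theorem A.** *Let $G$ be a residually finite group that either*

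*(a) has a finite presentation with more generators than relators, or*

*(b) is a $\mathrm{PD}_3$-group.*

*Then every monic class of $G$ is fibred. Its kernel is free in case (a), and a closed surface group in case (b).*

**Theorem B.** *Let $G,G'$ be any finitely generated groups with $\widehat G\cong\widehat{G'}$. There is a linear isomorphism $L\colon H^1(G;\mathbb Q)\to H^1(G';\mathbb Q)$ such that both $L$ and $L^{-1}$ carry fibred classes to monic classes.*

Let $\mathcal C$ be the class of groups that are virtually a finite direct product in which each factor is finitely presented and LERF, or is as in Theorem A.

**Theorem C.** *In Theorem B, if $G\in\mathcal C$, then $L^{-1}$ carries fibred classes to fibred classes. If also $G'\in\mathcal C$, then $L$ is a bijection between the two sets of fibred classes.*

This improves (HK2) in two ways. The class of groups is larger, and the whole set of fibred classes is determined rather than only its non-emptiness. The class $\mathcal C$ contains every residually finite, finitely generated one-relator group. By [BS], it contains every mapping torus of an injective endomorphism of a finitely generated free group. Such groups need not be LERF.

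**Corollary D.**

1. *A residually finite group of positive deficiency that has the profinite completion of a finitely generated group with a fibred class is (finitely generated free)-by-$\mathbb Z$.*
2. *A residually finite $\mathrm{PD}_3$-group with the profinite completion of a closed hyperbolic 3-manifold group is itself such a group.*

Part 2 replaces LERF by residual finiteness in (HK3). Sections 2–4 prove Theorem A, and Section 5 proves Theorem B. Section 6 gives the deductions and examples showing that the hypotheses are needed.

## 2. Lifting from poly-ℤ quotients

The strategy of lifting inverse matrices from quotients comes from Sikorav [Si]. The induction below is modelled on the complexity arguments of Ian Hughes; see [DHS].

Let $\Gamma=\Gamma_0\ge\Gamma_1\ge\cdots$ be normal subgroups with trivial intersection. Assume that each $\Gamma_j/\Gamma_{j+1}$ is finitely generated free abelian, and that $\Gamma/\Gamma_1=\langle t\rangle\cong\mathbb Z$. Each $\mathbb Z[\Gamma/\Gamma_j]$ is a Noetherian domain, with Ore division ring $D_j$. For a non-principal ultrafilter $\omega$, the ring $\mathbb Z\Gamma$ embeds in the division ring $\prod_\omega D_j$.

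Refine the chain to a subnormal series $\Gamma=S_0\triangleright S_1=\Gamma_1\triangleright S_2\triangleright\cdots$, with $S_i/S_{i+1}=\langle s_i\rangle\cong\mathbb Z$. Let $\mathcal D_i$ be the division subring of $\prod_\omega D_j$ generated by $S_i$.

The powers of $s_i$ are linearly independent over $\mathcal D_{i+1}$, since the corresponding statement holds in $D_j$ for large $j$. Hence $\mathcal D_i$ is the Ore division ring of the skew Laurent polynomial ring $\mathcal D_{i+1}[s_i^{\pm1}]$. It therefore embeds in the skew Laurent series ring $\mathcal D_{i+1}((s_i))$, which defines the *coefficients* of an element $x\in\mathcal D_i$.

Write $x=a^{-1}b$ with $a,b$ Laurent polynomials. Each coefficient of $x$ is a fixed rational expression in conjugates of the coefficients of $a$ and $b$. Consequently:

$(\ast)$ If $x$ is represented by $(x_j)$, each coefficient of $x$ is represented by the corresponding coefficients of the $x_j$.

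**Lemma 2.1.** *If $x\in\mathcal D_i$ is represented by elements $x_j\in\mathbb Z[S_i/\Gamma_j]$, then $x\in\mathbb ZS_i$.*

*Proof.* A *monomial* in $\mathcal D_i$ is a rational multiple of an element of $S_i$. A *child* of $x\in\mathcal D_i$ is an element $s_i^ncs_i^{-n}\in\mathcal D_{i+1}$, where $c$ is a coefficient of $x$. Children of monomials are monomials.

Call $x$ *terminating* if there is no infinite sequence of non-monomials starting at $x$ in which each term is a child of the previous one. We can argue by induction on terminating elements, with monomials as the base case. We first show that every element terminates. This is clear if the series $(S_i)$ is finite, so suppose it is infinite.

*Elements of $\mathbb QS_i$ terminate.* Let $x\in\mathbb QS_i$, and choose $j$ with $gh^{-1}\notin\Gamma_j$ for all distinct $g,h$ in its support. Since $\Gamma_j$ is normal, this property passes to children. So the descendants of $x$ that lie in $\mathbb Q\Gamma_j$ are monomials.

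*Terminating elements form a ring.* Let $z_i$ lie in the $\mathbb Q$-algebra generated by a finite set $F_i$ of terminating elements. Let $z_i,z_{i+1},\dots$ be successive children. Each coefficient of a product of Laurent series is a finite sum. So there are finite sets $F_k$ such that $z_k$ lies in the algebra generated by $F_k$, and every member of $F_{k+1}$ is a child of a member of $F_k$. By König's lemma some $F_k$ consists of monomials. Then $z_k\in\mathbb QS_k$, and the sequence reaches a monomial.

*Inverses of terminating elements terminate.* Every child of $x^{-1}$ lies in the algebra generated by the nonzero children of $x$ and their inverses. The claim follows by induction on $x$.

Thus the terminating elements form a division ring containing $S_i$, which must be $\mathcal D_i$.

We now prove the lemma by induction on $x$. It is clear for monomials. In general write $ax=b$ as above. Then $a_jx_j=b_j$ for $\omega$-almost all $j$. Highest and lowest degrees are additive, so the exponents of $s_i$ occurring in these $x_j$ lie in a fixed finite interval. By $(\ast)$, the element $x$ has finitely many nonzero coefficients, and each satisfies the hypothesis of the lemma. By induction they lie in $\mathbb ZS_{i+1}$. ∎

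**Proposition 2.2.** *Let $d\colon P\to P'$ be a map of finitely generated projective $\mathbb Z\Gamma$-modules. Suppose that for all large $j$ it becomes injective over $\mathbb Z[\Gamma/\Gamma_j]$, and surjective over both Novikov rings $\mathbb Z[\Gamma_1/\Gamma_j]((t))$ and $\mathbb Z[\Gamma_1/\Gamma_j]((t^{-1}))$. Then $d$ is injective, and its cokernel is finitely generated and projective over $\mathbb Z\Gamma_1$.*

*Proof.* Write $P=(\mathbb Z\Gamma)^a\epsilon$ and $P'=(\mathbb Z\Gamma)^b\epsilon'$ with idempotent matrices $\epsilon,\epsilon'$. Let $d$ be right multiplication by $A=\epsilon A\epsilon'$. After any change of rings, an inverse of $d$ is the unique matrix $Y=\epsilon'Y\epsilon$ with $AY=\epsilon$ and $YA=\epsilon'$.

By flatness, $d$ is injective over $D_j$. It is therefore injective over the division ring of Laurent series in $t$ that contains both $D_j$ and $\mathbb Z[\Gamma_1/\Gamma_j]((t))$. It follows that $d$ is bijective over all three rings. So its inverse $Y_j$ has entries in $D_j$ whose coefficients lie in $\mathbb Z[\Gamma_1/\Gamma_j]$.

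Hence $d$ is bijective over $\prod_\omega D_j$, and so over the division subring $\mathcal D_0$, with inverse represented by $(Y_j)$. By $(\ast)$ and Lemma 2.1, expanding this inverse gives an inverse $Y_+$ over $\mathbb Z\Gamma_1((t))$. In the same way there is an inverse $Y_-$ over $\mathbb Z\Gamma_1((t^{-1}))$.

We finish with a finite domination argument, as in [R]. For $u\in P'$ set
$$\rho(u)=[uY_+]_{<0}+[uY_-]_{\ge0},$$
where the brackets select powers of $t$. This is a finite sum. The map $u\mapsto\rho(u)\epsilon$ is a $\mathbb Z\Gamma_1$-linear left inverse of $d$. So $d$ is injective with $\mathbb Z\Gamma_1$-projective cokernel. Moreover,
$$u-\rho(u)A=\big([uY_+]_{\ge0}-[uY_-]_{\ge0}\big)A=\big([uY_-]_{<0}-[uY_+]_{<0}\big)A.$$
The exponents of $t$ in this vector are bounded below and above, independently of $u$. So the cokernel is finitely generated over $\mathbb Z\Gamma_1$. ∎

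## 3. Modules over ℤᵐ ⋊ ℤ

Let $\Lambda=\mathbb Z[\mathbb Z^m]$, let $\sigma\in\mathrm{GL}_m(\mathbb Z)$, and let $\Omega=\Lambda[t^{\pm1};\sigma]$. Every maximal ideal of $\Lambda$ has finite residue field.

**Proposition 3.1.** *Let $d\colon P\to P'$ be a map of finitely generated projective $\Omega$-modules, with cokernel $M$. Suppose there is an integer $s$ such that, for every maximal ideal $\mathfrak m\subset\Lambda$, the map $\Lambda/\mathfrak m\otimes_\Lambda d$ is injective with cokernel of dimension $s$. Then $d$ is injective, $M$ is finitely generated over $\Lambda$, and $d$ becomes surjective over $\Lambda((t))$ and $\Lambda((t^{-1}))$.*

*Proof.* **Step 1: for $0\ne f\in\Lambda$, some maximal ideal contains no $\sigma^i(f)$, $i\in\mathbb Z$.** We use a point at which $\sigma$ acts as Frobenius, as in Borisov–Sapir [BS].

Choose a prime $p$ with $f\not\equiv0\pmod p$. For a large power $q$ of $p$, put $B=\mathbb Z^m/(\sigma-q)\mathbb Z^m$. Since $\det(\sigma-q)\equiv\pm1\pmod p$, the group $B$ is finite of order prime to $p$. Since $\|(\sigma-q)h\|\ge(q-\|\sigma\|)\|h\|$, the support of $f$ injects into $B$ for large $q$.

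Thus $f$ is nonzero in $\mathbb F_p[B]$, which is a product of finite fields. Let $\theta$ be a projection of $\Lambda$ onto one of these fields with $\theta(f)\neq0$. We have $\theta(\sigma g)=\theta(g)^q$ for all $g\in\Lambda$, so $\ker\theta$ is as required.

**Step 2: $M$ has rank $s$ over $\Lambda$.** Diagonalise a presentation matrix of $M$ over the noncommutative principal ideal domain $\operatorname{Frac}(\Lambda)[t^{\pm1};\sigma]$. For a suitable $f\ne0$, put $\Lambda'=\Lambda[\sigma^i(f)^{-1}:i\in\mathbb Z]$. We can choose $f$ so that the diagonalisation takes place over $\Lambda'[t^{\pm1};\sigma]$, and every nonzero diagonal entry has units of $\Lambda'$ as its extreme coefficients.

Then $\Lambda'\otimes_\Lambda M$ is free over $\Lambda'$. Reducing at the maximal ideal from Step 1 shows that its rank is $s$.

**Step 3: every $M_{\mathfrak m}$ is finitely generated.** Lift a basis of $M/\mathfrak mM$ to $P'$. This gives a map
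$$P_{\mathfrak m}\oplus\Lambda_{\mathfrak m}^s\to P'_{\mathfrak m}$$
that is bijective modulo $\mathfrak m$. Both sides are projective, hence free, over the local ring $\Lambda_{\mathfrak m}$. The restriction to each finite-rank free summand is split injective. So the map is injective, and its cokernel is a direct limit of projective modules, hence torsion-free.

By Step 2 this cokernel has rank zero, so it vanishes. Thus $M_{\mathfrak m}\cong\Lambda_{\mathfrak m}^s$, and $d$ is injective.

**Step 4: conclusion.** Let $e_1,\dots,e_n$ generate $M$ over $\Omega$. Let $M_{\ge k}$ be the $\Lambda$-span of the $t^ie_l$ with $i\ge k$.

Suppose $M_{\ge0}\ne M_{\ge1}$, and choose $\mathfrak m$ at which their localisations differ. Since $\Lambda/\mathfrak m$ is finite, $\sigma^r\mathfrak m=\mathfrak m$ for some $r\ge1$. So $t^r$ acts bijectively on $M_{\mathfrak m}$. The submodules $t^{-kr}(M_{\ge0})_{\mathfrak m}$, for $k\ge0$, then ascend strictly. This contradicts Step 3.

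Hence the column $e=(e_l)$ satisfies $e=B_+e$ for a matrix $B_+$ involving only positive powers of $t$. Similarly $e=B_-e$ with only negative powers. The matrices $1-B_\pm$ are invertible over the respective Novikov rings, so $M$ vanishes over both. The two relations also show that finitely many of the $t^ie_l$ span $M$ over $\Lambda$. ∎

## 4. Proof of Theorem A

Until §4.4, let $G$ satisfy (a), or be an orientable group as in (b). We do not yet assume residual finiteness. Let $\varphi\colon G\twoheadrightarrow\mathbb Z$ be monic, with kernel $K$. These hypotheses pass to finite-index subgroups, after rescaling $\varphi$.

### 4.1. A chain complex

In case (a), add trivial relators so that the deficiency is exactly one. Apply Nielsen moves so that some generator $t$ has $\varphi(t)=1$. The presentation gives a partial free resolution $C$ of $\mathbb Z$ with
$$C_2=P=(\mathbb ZG)^n,\quad C_1=\mathbb ZG\,e\oplus P',\quad P'=(\mathbb ZG)^n,\quad C_0=\mathbb ZG,\quad\partial e=t-1.$$

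In case (b), choose $t$ with $\varphi(t)=1$. There is a finite projective resolution $C$ with
$$C_3=\mathbb ZG,\quad C_2=\mathbb ZG\,f\oplus P,\quad C_1=\mathbb ZG\,e\oplus P',\quad C_0=\mathbb ZG,$$
where $\partial e=t-1$ and $\partial_3(1)\in(t-1)f+P$.

To construct it, start with a finite projective resolution of length three whose first differential comes from a generating set containing $t$. The dual map $C_2^*\to C_3^*$ presents $H^3(G;\mathbb ZG)=\mathbb Z$. By Schanuel's argument, two finite projective presentations of a module become isomorphic after adding identity maps $Q\to Q$ and zero maps $Q\to0$. Compare this presentation with the standard one given by the same generators. Add the corresponding elementary complexes to $C$ in degrees $(3,2)$ and $(2,1)$. Cancelling the identity summand in degrees $(3,2)$ then gives the stated form.

In both cases let $d\colon P\to P'$ be the component of $\partial_2$, and let $M=\operatorname{coker}d$. Since $\mathbb ZG/\mathbb ZG(t-1)\cong\mathbb ZK$, the differentials induce a complex of $\mathbb ZK$-modules
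$$\mathbb ZK\xrightarrow{\ \beta\ }M\xrightarrow{\ \gamma\ }\mathbb ZK,\qquad\operatorname{coker}\gamma=\mathbb Z.$$
Here $\beta=0$ in case (a), and $\beta(1)=[\partial f]$ in case (b).

For $S\trianglelefteq G$ with $S\le K$, a subscript $S$ denotes $S$-coinvariants. Naturally in $S$, we have
$$H_1(S)=\ker\gamma_S/\operatorname{im}\beta_S.\tag{1}$$
In case (b), if $d_S$ is injective, we also have
$$H_2(S)=\ker\beta_S,\qquad H_3(S)=0.\tag{2}$$

To see this, divide $C_S$ by the subcomplex generated by $e$, and in case (b) also by the one generated by $C_3$. Both are acyclic, because $t-1$ is not a zero divisor in $\mathbb Z[G/S]$. The quotient has $\mathbb Z[K/S]$ in degree zero and $P'_S$ in degree one. In degree two it has $P_S$ in case (a). In case (b) the degree-two term contains $P_S$ with quotient $\mathbb Z[K/S]$. Both formulas follow.

### 4.2. Finite covers

**Lemma 4.1.** *Let $S\trianglelefteq G$ have finite index in $K$. Then $d_S$ is injective, $M_S$ is a finitely generated projective $\mathbb Z[K/S]$-module, and $H_1(S)$ is finitely generated free abelian. In case (b), $H_2(S)\cong\mathbb Z$.*

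*Proof.* The subgroup $U=S\langle t\rangle$ has finite index and $U\cap K=S$. So $H_1(S)$ is finitely generated, and by (1) so is the abelian group $M_S$.

Choose $r\geq1$ with $t^r$ central in $G/S$, and let $k$ be a prime field. The $k[t^{\pm r}]$-modules $k\otimes P_S$ and $k\otimes P'_S$ are free of equal finite rank. This is clear in case (a). In case (b), the difference of the ranks is the Euler characteristic of the orientable $\mathrm{PD}_3$-group $S\langle t^r\rangle$, which is zero.

The cokernel of $k\otimes d_S$ is finite-dimensional, so $k\otimes d_S$ is injective. As this holds for every $k$, the map $d_S$ is injective and $M_S$ is torsion-free. A $\mathbb Z$-free module of finite projective dimension over the integral group ring of a finite group is projective [Br, VI.8]. So $M_S$ is projective.

In case (a), $H_1(S)\le M_S$ is torsion-free. In case (b), the module $H_1(U;k[t^{\pm1}])$ is torsion. Shapiro's lemma, duality and universal coefficients therefore give
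$$H_2(S;k)\cong H_2(U;k[t^{\pm1}])\cong H^1(U;k[t^{\pm1}])\cong\operatorname{Ext}^1_{k[t^{\pm1}]}(k,k[t^{\pm1}])\cong k.$$
By (2), $H_2(S)$ is finitely generated free abelian. Universal coefficients over $\mathbb Z$ now show that $H_2(S)\cong\mathbb Z$ and that $H_1(S)$ is torsion-free. ∎

### 4.3. The prosolvable residual

For a group $H$, let $R(H)$ be the intersection of the kernels of all homomorphisms from $H$ to finite solvable groups. The use of solvable quotients follows [FV]. The plan of proving that the residual is perfect was suggested by Jaikin-Zapirain's work on the genus of free groups [J2].

**Proposition 4.2.** *In case (b) assume $H_1(K)\ne0$. Then $R=R(K)$ is perfect. The group $\bar K=K/R$ is finitely generated free in case (a), and is the fundamental group of a closed aspherical surface in case (b).*

*Proof.* Define
$$K_0=K,\qquad N_j=[K_j,K_j],\qquad K_{j+1}=N_jK_j^{(j+2)!}.$$
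These subgroups are normal in $G$. By Lemma 4.1 and induction, $K/K_j$ is finite solvable and $K_j/N_j$ is finitely generated free abelian.

Any homomorphism from some $K_i$ to a finite solvable group kills $K_j$ for large $j$. Hence $R=\bigcap K_j$, and $R$ dies in every finite solvable quotient of every $K_i$. In particular $R\le N_j\le K_{j+1}$, so $R=\bigcap N_j$. Also $N_j/N_{j+1}\le K_{j+1}/N_{j+1}$ is finitely generated free abelian. Thus $\Gamma=G/R$, with the chain induced by
$$G\ge K\ge N_0\ge N_1\ge\cdots,$$
is as in Section 2.

**$M_R$ is finitely generated projective over $\mathbb Z\bar K$.** Fix $j$. Put $\Lambda=\mathbb Z[K_j/N_j]$ and $\Omega=\mathbb Z[K_j\langle t\rangle/N_j]$, and regard $d_{N_j}$ as a map of finitely generated projective $\Omega$-modules.

For a maximal ideal $\mathfrak m$, the map $\Lambda\to\Lambda/\mathfrak m$ factors through $\mathbb Z[K_j/S]$, where $S=N_jK_j^r$ for some $r\geq1$. By Lemma 4.1, $d_S$ is split injective over this commutative ring, with finitely generated projective cokernel. The integral group ring of a finite group has no nontrivial idempotents, so the cokernel has constant rank. Evaluating at the augmentation shows that this rank is $\operatorname{rank}_{\mathbb Z}M_{K_j}$, which does not depend on $\mathfrak m$.

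So Proposition 3.1 applies. We have $\Lambda((t))\otimes_\Omega\mathbb Z[G/N_j]=\mathbb Z[K/N_j]((t))$, and likewise for $t^{-1}$. Proposition 2.2 now shows that $d_R$ is injective and that $M_R$ is finitely generated projective over $\mathbb Z\bar K$.

**$R$ is perfect.** By Proposition 3.1 and (1), $H_1(N_j)$ is finitely generated over $\Lambda$. So $K_j/[N_j,N_j]$ is a finitely generated metabelian group, and is residually finite by Hall's theorem [Ha]. Hence $R\le[N_j,N_j]$, and the map $H_1(R)\to H_1(N_j)$ is zero.

Let $z\in\ker\gamma_R$ and $w=\beta_R(1)$. By (1), their images in $M_{N_j}$ satisfy $z_j=c_jw_j$ for some $c_j\in\mathbb Z[K/N_j]$. View $M_R$ as a direct summand of $(\mathbb Z\bar K)^a$.

If $w=0$, then all $z_j$ vanish, so $z=0$. Otherwise choose a nonzero coordinate $w^{(l)}$. The element $c=z^{(l)}(w^{(l)})^{-1}\in\mathcal D_1$ is represented by the $c_j$. By Lemma 2.1, $c\in\mathbb Z\bar K$, and $z=cw$. Thus $H_1(R)=0$.

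**Identifying $\bar K$.** In case (a), the sequence $0\to M_R\to\mathbb Z\bar K\to\mathbb Z\to0$ is exact. So $\bar K$ is finitely generated of cohomological dimension at most one, and is free by Stallings' theorem [St].

In case (b), $K_1\ne K$, while $\ker\beta_{K_1}=H_2(K_1)$ has rank one. So $w\ne0$. Since $\mathbb Z\bar K$ is a domain, $\beta_R$ is injective. Thus $\bar K$ is of type FP, and $R$ is acyclic by (2). Consequently $C_R$ is a finite projective resolution over $\mathbb Z\Gamma$.

Using the Wang sequence for $\Gamma=\bar K\rtimes\mathbb Z$, and then duality for $G$, we get
$$H^i(\bar K;\mathbb Z\bar K)\cong H^{i+1}(\Gamma;\mathbb Z\Gamma)=H^{i+1}(G;\mathbb Z\Gamma)\cong H_{2-i}(R).$$
So $\bar K$ is a $\mathrm{PD}_2$-group with infinite abelianisation. By Eckmann–Müller [EM], it is a surface group. ∎

### 4.4. Using residual finiteness

Now let $G$ be as in Theorem A, with $\varphi$ monic.

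In case (b), first pass to an orientable finite-index subgroup for which $H_1(K)\neq0$. To find one, take the preimage of a nontrivial cyclic subgroup of the image of $K$ in a finite quotient. By Lemma 4.1, $H_1(K)$ is then infinite, so Proposition 4.2 applies to all further finite-index subgroups.

Let $U\trianglelefteq G$ have finite index, and put $R_U=R(K\cap U)$. By Proposition 4.2, $R_U$ is perfect. Also $K/R_U$ is finitely generated, and is virtually free or virtually a surface group.

We claim that $K/R_U$ is torsion-free. Given $g\in K$, let $U_g=U\langle g\rangle$. Clearly $R_U\le R(K\cap U_g)$. Conversely, $R(K\cap U_g)$ is perfect and is contained in $K\cap U$, so it dies in every solvable quotient of $K\cap U$. Hence $R(K\cap U_g)=R_U$. The image of $g$ therefore lies in $(K\cap U_g)/R(K\cap U_g)$, which is torsion-free by Proposition 4.2.

So $K/R_U$ is free in case (a), by [St]. In case (b) it is a $\mathrm{PD}_2$-group [Br, VIII.10], hence a surface group.

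Since $R_U$ and $R(K)$ are perfect, the surjection $K/R_U\to K/R(K)$ is an isomorphism on abelianisations. Finitely generated free groups, and closed surface groups, are Hopfian and are determined within their class by their abelianisations. So the surjection is an isomorphism, and
$$R(K)=R_U\le U.$$
Since $U$ is arbitrary and $G$ is residually finite, $R(K)=1$. Thus $K$ is finitely generated free, or a surface group.

In case (b), the kernel in the original group is a torsion-free finite extension of a surface group, and so is also a surface group. ∎

## 5. Proof of Theorem B

### 5.1. The linear map

Let $H$ be the torsion-free abelianisation of $G$, and let $X=\operatorname{Hom}(H,\mathbb Z)$. Let $T=\operatorname{Spec}\mathbb ZH$, so that $T(B)=X\otimes B^\times$ for a commutative ring $B$. For a subtorus $N$, write $X_N\le X$ for its cocharacter lattice. Primes denote the corresponding objects for $G'$.

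The profinite isomorphism induces an isomorphism $\Phi\colon X\otimes\widehat{\mathbb Z}\to X'\otimes\widehat{\mathbb Z}$, with $\ell$-adic components $\Phi_\ell$. It also induces group isomorphisms $\Phi\colon T(B)\to T'(B)$ whenever $B$ is a directed union of finite rings.

Call rational affine subspaces $A\subset X\otimes\mathbb Q$ and $A'\subset X'\otimes\mathbb Q$ *compatible* if $\Phi_\ell(A(\mathbb Q_\ell))=A'(\mathbb Q_\ell)$ for all but finitely many $\ell$. The following construction is a variant of the specialisations in [Li, HK, Su].

**Lemma 5.1.** *There is a linear isomorphism $L\colon X\otimes\mathbb Q\to X'\otimes\mathbb Q$ with $L(A)=A'$ for every compatible pair.*

*Proof.* The conditions $L(A)\subset A'$ are affine linear equations over $\mathbb Q$ in the entries of $L$. Finitely many of them imply all the others, so some $\Phi_\ell$ satisfies them all. The solution space is therefore nonempty, and the determinant does not vanish identically on it. Choose a rational point where the determinant is nonzero. ∎

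This property is symmetric in $(\Phi,L)$ and $(\Phi^{-1},L^{-1})$. So it suffices to prove that **if $\varphi$ is not monic, then $L\varphi$ is not fibred.**

### 5.2. Alexander schemes

Scale $\varphi$ to be onto $\mathbb Z$. Choose a finite-index $U\le G$ such that $H_1(U\cap\ker\varphi)$ is not finitely generated, and let $U'\le G'$ correspond to $U$.

Let $I_U$ be the augmentation ideal. Let $V\subset T$ be the closed subscheme defined by the first Fitting ideal of $\mathbb ZH\otimes_{\mathbb ZU}I_U$, and define $V'$ likewise.

For $\chi\in T(B)$, the module $B\otimes_\chi I_U$ represents crossed homomorphisms from $U$ to $B$-modules, with $U$ acting through $\chi$. Crossed homomorphisms into finite modules depend only on $\widehat U$. Fitting ideals commute with base change. Hence
$$\Phi(V(B))=V'(B)\tag{3}$$
for finite rings $B$, and therefore for directed unions of finite rings.

If $v$ is a rational-valued valuation on a field $F$ and $y\in T'(F)$, write $v(y)=v\circ y\in X'\otimes\mathbb Q$. The next lemma is a standard valuation obstruction to fibring.

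**Lemma 5.2.** *If $y\in V'(F)$ and $\psi=v(y)\ne0$, then $\psi$ is not fibred.*

*Proof.* The crossed homomorphisms $U'\to F_y$ form a space of dimension at least two, so one of them is not principal. Thus $U'$ acts affinely on $F$, with linear part $y$ and no global fixed point.

Choose $u\in U'$ with $\psi(u)<0$. It has a unique fixed point, so some commutator $c=[u,g]$ acts as a nontrivial translation. The elements $u^ncu^{-n}\in U'\cap\ker\psi$ translate by unbounded amounts. But $U'\cap\ker\psi$ acts by isometries, and a finitely generated group of isometries of an ultrametric space has bounded orbits. ∎

View $\varphi$ as a cocharacter $\tau\mapsto\tau^\varphi$ of $T$.

**Lemma 5.3.** *At least one of the following holds.*

*(i) For some prime $p$, we have $\tau^\varphi\in V(\overline{\mathbb F}_p)$ for all $\tau\in\overline{\mathbb F}_p^\times$.*

*(ii) We have $\tau^\varphi\in V(\overline{\mathbb Q})$ for some $\tau\in\overline{\mathbb Q}^\times$ with $v(\tau)\ne0$, where $v$ is a $p$-adic valuation for some $p$.*

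*Proof.* The sequence
$$0\to H_1(U;\mathbb Z[t^{\pm1}])\to\mathbb Z[t^{\pm1}]\otimes_{\mathbb ZU}I_U\to(t^r-1)\to0$$
splits, where $\varphi(U)=r\mathbb Z$. So the ideal $J$ defining the pullback of $V$ along $\varphi$ is the zeroth Fitting ideal of $H_1(U;\mathbb Z[t^{\pm1}])$. It annihilates this module, which is not finitely generated over $\mathbb Z$.

Hence there is a prime ideal $\mathfrak p\supset J$ such that $\mathbb Z[t^{\pm1}]/\mathfrak p$ is not finitely generated over $\mathbb Z$. If $\mathfrak p=0$ or $\mathfrak p=(p)$, we get (i). Otherwise the quotient is $\mathbb Z[\tau^{\pm1}]$ for an algebraic number $\tau$ that is not an algebraic unit. This gives (ii). ∎

**Proof of Theorem B in case (i).** Work with points over $k=\overline{\mathbb F}_p$. Let $S$ be maximal among subtori of $T$ that lie in $V(k)$ and contain the image of $\varphi$.

By (3), the Zariski closure $S'$ of the divisible group $\Phi(S)$ is a subtorus lying in $V'(k)$. Likewise, the closure of $\Phi^{-1}(S')$ is a subtorus in $V(k)$ containing $S$. By maximality, $\Phi(S)=S'$.

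Taking $\ell$-adic Tate modules for $\ell\ne p$ shows that $X_S\otimes\mathbb Q$ and $X_{S'}\otimes\mathbb Q$ are compatible. So a nonzero multiple $\psi$ of $L\varphi$ lies in $X_{S'}$. Apply Lemma 5.2 to $t^\psi\in V'(k(t))$ with the $t$-adic valuation. ∎

Case (ii) needs two more lemmas.

### 5.3. Components in positive characteristic

For an irreducible closed subset $Z$ of a torus, let $N_Z$ be the identity component of its stabiliser. Let $S_Z$ be the subgroup generated by $ZZ^{-1}$. It is a subtorus, because an irreducible constructible set containing the identity generates a closed connected subgroup [Bo, I.2.2].

**Lemma 5.4.** *Let $k=\overline{\mathbb F}_q$ with $q$ prime, and let $Z$ be an irreducible component of $V(k)$. Then $Z'=\Phi(Z)$ is a component of $V'(k)$, and $\Phi(N_Z)=N_{Z'}$. Moreover, there is a $\mathbb Q$-linear map*
$$\lambda\colon X_{S_Z}\otimes\mathbb Q\to(X'/X_{N_{Z'}})\otimes\mathbb Q$$
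*that agrees with the map induced by $\Phi_\ell$ for every $\ell\ne q$.*

*Proof.* The completed local ring of $T_k$ at $1$ is $\mathcal O=\varprojlim k[H/q^aH]$. Let $\mathfrak n$ be its maximal ideal. Use $\Phi_q$ to identify $\mathcal O$ with the corresponding ring for $T'$.

For $x\in V(k)$, let $J_x\subset\mathcal O$ be the ideal of the formal germ of $x^{-1}(V_k)_{\rm red}$. Define $J'_y$ similarly. Apply (3) to the finite-dimensional quotients of $\mathcal O$, and take radicals. Completed local rings of reduced varieties are reduced, so
$$J_x=J'_{\Phi(x)}.$$

Let $W$ and $W'$ be the sets of smooth points of local dimension $\dim Z$ in the two reduced varieties. Then $\Phi(W)=W'$. On a smooth variety the sheaves of principal parts are locally free. So for each $a$, the assignment $x\mapsto(J_x+\mathfrak n^a)/\mathfrak n^a$ is a morphism from $W$ to a Grassmannian, and likewise for $W'$. Hence
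$$\{(x,y)\in W\times W':J_x=J'_y\}$$
is closed in $W\times W'$. It contains the graph of $\Phi|_W$, so it has an irreducible component $Y$ whose first projection is dense in $Z$. The second projection of $Y$ lies in one component $Z_1$ of $V'(k)$. Put $N'=N_{Z_1}$.

For $(x,y)\in Y$ we have $J'_y=J'_{\Phi(x)}$. So $\Phi(x)y^{-1}Z_1$ is the component of $V'(k)$ through $\Phi(x)$. There are finitely many components, so the abstract homomorphism
$$\theta\colon T(k)\times T'(k)\to T'(k)/N',\qquad\theta(x,y)=\Phi(x)y^{-1}N',$$
takes finitely many values on $Y$.

Let $\Theta$ be the subtorus generated by $YY^{-1}$. The abelian group $\theta(\Theta)$ is both finitely generated and divisible, hence trivial. So $\theta$ is constant on $Y$, and the component $Z'=\Phi(x)y^{-1}Z_1$ does not depend on $(x,y)\in Y$.

The torus $\Theta$ projects onto $S_Z$. Its image in $S_Z\times(T'/N')$ is therefore a subtorus that is the graph of $\Phi\bmod N'$ on $S_Z$. This graph projects to $S_Z$ by a bijective isogeny. Its rational cocharacter space is thus the graph of a linear map $\lambda$. Taking Tate modules shows that $\lambda$ agrees with $\Phi_\ell$ for $\ell\neq q$.

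A bijective isogeny is a homeomorphism. So $\Phi\bmod N'$ is Zariski continuous on $S_Z$, and hence on $Z$, which lies in one coset. Since a dense subset of $Z$ maps into $Z'$, we get $\Phi(Z)\subset Z'$. By symmetry, $\Phi^{-1}(Z')$ lies in a component of $V(k)$, which must be $Z$. So $\Phi(Z)=Z'$.

Finally, $\Phi$ matches the stabilisers of $Z$ and $Z'$. It therefore matches their maximal divisible subgroups $N_Z$ and $N_{Z'}=N'$. ∎

### 5.4. A Kummer argument

The next argument is of the kind used for the support problem [CS]. For a number field $E$, an element of $E^\times\otimes\widehat{\mathbb Z}$ has a reduction in the multiplicative group of almost every residue field. A discrete valuation on $E$ extends to a map $E^\times\otimes\widehat{\mathbb Z}\to\widehat{\mathbb Z}$.

**Lemma 5.5.** *Let $z_1,\dots,z_n\in E^\times\otimes\widehat{\mathbb Z}$, and let $v$ be a discrete valuation on $E$. Suppose that at almost every prime of $E$, some $z_i$ reduces to $1$. Then $v(z_i)=0$ for some $i$.*

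*Proof.* Suppose not. Let $w$ be the number of roots of unity in $E$. Since $\widehat{\mathbb Z}$ is torsion-free, we can choose $m$ such that every $v(z_i)$ has order greater than $wn$ in $\mathbb Z/m$. Choose $a_i\in E^\times$ congruent to $z_i$ modulo $m$-th powers.

Put $F=E(\mu_m)$ and $\Delta=\operatorname{Gal}(F/E)\le(\mathbb Z/m)^\times$. The kernel of $E^\times/E^{\times m}\to F^\times/F^{\times m}$ is $H^1(\Delta;\mu_m)$. It is killed by $m$, and by $\delta-1$ for every $\delta\in\Delta$ because $\Delta$ is abelian. The greatest common divisor of these integers is $|\mu_m(E)|$, so the kernel is killed by $w$.

Hence $[F(a_i^{1/m}):F]>n$ for all $i$. In $\operatorname{Gal}(F(a_1^{1/m},\dots,a_n^{1/m})/F)$, the $n$ subgroups fixing the individual radicals have index greater than $n$. So they do not cover the group. By Chebotarev's theorem, there are infinitely many primes of $F$ at which no $a_i$ is an $m$-th power. This contradicts the hypothesis. ∎

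### 5.5. Case (ii)

Let $x=\tau^\varphi$. We will find a point of $V'(\overline{\mathbb Q})$ with valuation $L(v(x))=v(\tau)L\varphi$. Lemma 5.2 then finishes the proof.

Let $Z$ be a component of $V(\overline{\mathbb Q})$ containing $x$. Put $N=N_Z$ and $S=S_Z$. Choose a number field $E$ over which $x$ and all components of $V(\overline{\mathbb Q})$ and $V'(\overline{\mathbb Q})$ are defined.

By spreading out, for almost every prime $\mathfrak q$ of $E$, the geometric components modulo $\mathfrak q$ are the reductions of those in characteristic zero. For almost every $\mathfrak q$, the associated tori $N_{(\cdot)}$ and $S_{(\cdot)}$ also keep their cocharacter lattices.

Apply Lemma 5.4 to the reductions $Z_{\mathfrak q}$. The resulting torus $N'$ and map $\lambda$ do not depend on $\mathfrak q$, since they are determined by $\Phi_\ell$ for any $\ell$ different from the residue characteristic. Using two different residue characteristics, we see that for *every* $\ell$,
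$$\Phi_\ell(X_N\otimes\mathbb Q_\ell)=X_{N'}\otimes\mathbb Q_\ell,$$
and $\lambda$ agrees with $\Phi_\ell$. In particular, $\lambda$ is integral. It defines a homomorphism of tori $\lambda\colon S\to T''=T'/N'$, which agrees with $\bar\Phi=\Phi\bmod N'$ over the algebraic closure of each residue field.

Let $\mathcal Y$ be the set of $y\in T''(\overline{\mathbb Q})$ such that
$$y\cdot\lambda(x^{-1}Z)=Z'/N'\tag{4}$$
for some component $Z'$ of $V'(\overline{\mathbb Q})$ with $N_{Z'}=N'$. This set is finite, because each $Z'/N'$ has finite stabiliser. Enlarge $E$ so that $\mathcal Y\subset T''(E)$, and scale $v$ so that $v(E^\times)=\mathbb Z$.

By spreading out again, for almost all $\mathfrak q$ the geometric solutions of (4) modulo $\mathfrak q$ are the reductions of the elements of $\mathcal Y$. By Lemma 5.4, $\bar\Phi(x\bmod\mathfrak q)$ is such a solution. So at almost every prime, one of the elements
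$$\bar\Phi(x)\,y^{-1}\in(X'/X_{N'})\otimes E^\times\otimes\widehat{\mathbb Z},\qquad y\in\mathcal Y,$$
reduces to $1$. If each of them had a coordinate of nonzero valuation, those coordinates would contradict Lemma 5.5. Hence $\bar\Phi(v(x))=v(y)$ for some $y\in\mathcal Y$.

By (4), $y$ has a lift $\tilde y$ with $\tilde yN'\subset V'(\overline{\mathbb Q})$. We have just shown that the affine subspaces
$$v(x)+X_N\otimes\mathbb Q\qquad\text{and}\qquad v(\tilde y)+X_{N'}\otimes\mathbb Q$$
are compatible. So $L(v(x))$ lies in the second one. Since $v(\overline{\mathbb Q}^\times)=\mathbb Q$, that subspace equals $v(\tilde yN'(\overline{\mathbb Q}))$. This gives the required point and proves Theorem B. ∎

## 6. Consequences and limits

**Proof of Theorem C.** By Theorem B, it suffices to show that monic classes are fibred for every group in $\mathcal C$. This holds for the factors, by (HK1) and Theorem A. It clearly passes to finite-index overgroups. It remains to show that it passes to a product $G_1\times G_2$.

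Let $\varphi$ be monic. If $\varphi$ vanishes on $G_2$, then $\varphi|_{G_1}$ is monic, hence fibred. So $\ker\varphi=\ker(\varphi|_{G_1})\times G_2$ is finitely generated. The case where $\varphi$ vanishes on $G_1$ is the same.

Otherwise choose $t_i\in G_i$ with $\varphi(t_1)=\varphi(t_2)\ne0$. Each $K_i=\ker(\varphi|_{G_i})$ is generated by the $\langle t_i\rangle$-conjugates of a finite set. So $\langle K_1,K_2,t_1t_2^{-1}\rangle$ is finitely generated, and it has finite index in $\ker\varphi$. ∎

**Proof of Corollary D.** Part 1 follows from Theorems A and B.

For part 2, let $G$ be the $\mathrm{PD}_3$-group. Closed hyperbolic 3-manifolds virtually fibre [Ag]. By Theorems A and B, a finite-index subgroup $U\le G$ is surface-by-$\mathbb Z$. By the Dehn–Nielsen–Baer theorem, $U$ is the fundamental group of a closed aspherical 3-manifold. We may take $U$ normal, and both it and the corresponding hyperbolic manifold orientable.

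Hyperbolicity is a profinite invariant of closed orientable aspherical 3-manifolds [WZ]. So $U$ is a cocompact lattice in $\operatorname{Isom}(\mathbb H^3)$. Its centraliser in $G$ is finite, hence trivial, so $G$ embeds in $\operatorname{Aut}(U)$. By Mostow rigidity, $\operatorname{Aut}(U)$ is the normaliser of $U$ in $\operatorname{Isom}(\mathbb H^3)$. Thus $G$ is a torsion-free cocompact lattice. ∎

Three examples show the limits of Theorem A.

**1. Residual finiteness is needed.** In Baumslag's group $\langle a,t\mid a^{a^t}=a^2\rangle$, the element $a$ dies in every finite quotient [Ba]. The kernel of the map to $\mathbb Z$ is $\langle a_i,\ i\in\mathbb Z\mid a_i^{a_{i+1}}=a_i^2\rangle$. It is perfect, is not finitely generated, and lies in every finite-index subgroup. So this class is monic but not fibred.

**2. Residual finiteness and finite presentability are not enough.** Let $Q$ be Higman's finitely presented infinite group without nontrivial finite quotients. Wise's Rips construction [W] gives a finitely presented residually finite group $G$ and a finitely generated $N\trianglelefteq G$ with $G/N\cong Q*\mathbb Z$.

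Let $K$ be the kernel of the induced map to $\mathbb Z$. For every finite-index $U\leq G$, the quotient $(K\cap U)/(N\cap U)$ is the free product of infinitely many copies of $Q$. It is perfect and not finitely generated. So the class is monic but not fibred.

**3. Non-vanishing cannot replace monicity.** The deficiency-one group
$$\langle a,b,t\mid tat^{-1}=a^2,\ t^{-1}bt=b^2\rangle$$
is residually finite, being an amalgam of residually finite groups along a common retract [BE]. The kernel of its map $\varphi$ to $\mathbb Z$ is $\mathbb Z[1/2]*\mathbb Z[1/2]$. By Kurosh's theorem, the finite-index subgroups of this kernel have finite-dimensional first homology over every field. So no first twisted Alexander polynomial vanishes.

However, killing $a$ or $b$ shows that neither $\varphi$ nor $-\varphi$ lies in the BNS invariant. Thus the groups of Theorem A need not lie in the classes $\mathsf{TAP}_1$ of [HK].

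## References

- [Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
- [Ba] G. Baumslag, *A non-cyclic one-relator group all of whose finite quotients are cyclic*, J. Austral. Math. Soc. 10 (1969).
- [BE] J. Boler, B. Evans, *The free product of residually finite groups amalgamated along retracts is residually finite*, Proc. Amer. Math. Soc. 37 (1973).
- [Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer.
- [Br] K. S. Brown, *Cohomology of Groups*, Springer.
- [BS] A. Borisov, M. Sapir, *Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms*, Invent. Math. 160 (2005).
- [CS] C. Corrales-Rodrigáñez, R. Schoof, *The support problem and its elliptic analogue*, J. Number Theory 64 (1997).
- [DHS] W. Dicks, D. Herbera, J. Sánchez, *On a theorem of Ian Hughes about division rings of fractions*, Comm. Algebra 32 (2004).
- [EM] B. Eckmann, H. Müller, *Poincaré duality groups of dimension two*, Comment. Math. Helv. 55 (1980).
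- [FV] S. Friedl, S. Vidussi, *Twisted Alexander polynomials detect fibered 3-manifolds*, Ann. of Math. 173 (2011).
- [Ha] P. Hall, *On the finiteness of certain soluble groups*, Proc. London Math. Soc. 9 (1959).
- [HK] S. Hughes, D. Kielak, *Profinite rigidity of fibring*, arXiv:2206.11347.
- [HKu] S. Hughes, M. Kudlinska, *On profinite rigidity amongst free-by-cyclic groups I: the generic case*, arXiv:2303.16834.
- [HLPSV] S. Hughes, C. Llosa Isenrich, P. Py, M. Stover, S. Vidussi, *Profinite rigidity of Kähler groups: Riemann surfaces and subdirect products*, arXiv:2501.13761.
- [J1] A. Jaikin-Zapirain, *Recognition of being fibered for compact 3-manifolds*, Geom. Topol. 24 (2020).
- [J2] A. Jaikin-Zapirain, *The finite and soluble genus of finitely generated free groups*, preprint.
- [Li] Y. Liu, *Finite-volume hyperbolic 3-manifolds are almost determined by their finite quotient groups*, Invent. Math. 231 (2023).
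- [R] A. Ranicki, *Finite domination and Novikov rings*, Topology 34 (1995).
- [Si] J.-C. Sikorav, *Fibered cohomology classes in dimension three, twisted Alexander polynomials and Novikov homology*, arXiv:1911.03251.
- [St] J. Stallings, *On torsion-free groups with infinitely many ends*, Ann. of Math. 88 (1968).
- [Su] A. I. Suciu, *Profinite completions and cohomology jump loci*, arXiv:2609.38675.
- [W] D. T. Wise, *A residually finite version of Rips's construction*, Bull. London Math. Soc. 35 (2003).
- [WZ] H. Wilton, P. Zalesskii, *Distinguishing geometries using finite quotients*, Geom. Topol. 21 (2017).
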